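\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{{\rm Im}\,}

\thanks{2020 Mathematics Subject Classification: 47B36, 81Q10, 37C55}
\begin{document}

\title[Singular continuous spectrum at a generic coupling]{Singular continuous spectrum of a quasi-periodic Schr\"odinger operator with a non-symmetric potential and a generic coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Main results}

We consider the quasi-periodic Schr\"odinger operator
\begin{equation}\label{op}
(H_{\lambda,\theta}u)_n=u_{n+1}+u_{n-1}+\lambda f(\theta+n\omega)u_n,\qquad \lambda>0,
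\end{equation}
on $\ell^2(\Z)$. Here $f$ is a real-analytic, real valued function on $\T=\R/\Z$. The frequency $\omega$ is Diophantine, that is, ${\rm dist}(k\omega,\Z)\geq \kappa|k|^{-\sigma}$ for some $\kappa,\sigma>0$ and all integers $k\neq0$. We keep $\omega$ and the phase $\theta$ fixed and let the coupling $\lambda$ vary. The function $f$ is called {\it symmetric} if $f(a-\theta)\equiv f(\theta)$ for some $a$, so that a translate of $f$ is even.

\begin{theorem}\label{main}
Let $\omega$ be Diophantine and let $f$ be real-analytic and not symmetric. Let $I$ be a compact interval of positive length such that, for each $t\in I$, the equation $f(\theta)=t$ has exactly two solutions in $\T$, counted with multiplicity. Then there are $\lambda_0>0$ and a compact interval $I'$, containing $I$ in its interior, with the following property. For almost every $\theta\in\T$, the set
$$
\{\lambda>\lambda_0:\ H_{\lambda,\theta}\ \text{has no eigenvalues in}\ \lambda I'\}
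$$
is a dense $G_\delta$ subset of $(\lambda_0,\infty)$. For these $\lambda$, the spectrum of $H_{\lambda,\theta}$ in $\lambda I'$ is non-empty and purely singular continuous.
\end{theorem}

Such an interval $I$ exists whenever the maximum of $f$ is non-degenerate and is attained at one point. Thus the theorem applies to an open and dense set of analytic functions. One says that $f$ is of {\it cosine type} if it has exactly two critical points, both non-degenerate. In this case we can take $I=f(\T)$, and $\lambda I'$ contains the whole spectrum when $\lambda$ is large.

For $f(\theta)=2\cos2\pi\theta$, Jitomirskaya \cite{J} proved that \eqref{op} has Anderson localization (pure point spectrum with exponentially decaying eigenfunctions) for all $\lambda>1$, provided that
\begin{equation}\label{arith}
{\rm dist}(2\theta+k\omega,\Z)\geq \kappa'(1+|k|)^{-\sigma'},\qquad k\in\Z,
\end{equation}
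for some $\kappa',\sigma'>0$. This condition holds for almost every $\theta$ and does not involve $\lambda$. Statements of this kind are known as arithmetic versions of localization. Ge, You and Zhao \cite{GYZ}, improving on Fr\"ohlich, Spencer and Wittwer \cite{FSW}, showed that \eqref{arith} implies localization for every {\it even} $f$ of cosine type and all $\lambda>\lambda_0(f,\omega)$. Han and Schlag \cite{HS} obtained a non-perturbative theorem for even analytic $f$ at energies with positive Lyapunov exponent and acceleration one.

Without evenness, localization is known for each {\it given} large $\lambda$ and most values of the other parameters; see Sinai \cite{Si}, Eliasson \cite{E97}, Bourgain and Goldstein \cite{BG}, Forman and VandenBoom \cite{FV}, and Cao, Shi and Zhang \cite{CSZ}. By the recent preprint \cite{SAL}, the exceptional phases of a given operator with positive Lyapunov exponent form a set of Hausdorff dimension zero. Ge and Jitomirskaya \cite{GJ} removed evenness from the sharp transition in frequency at acceleration one, and they report a counterpart for the transition in phase.

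It has remained unclear whether something like \eqref{arith} exists for non-even $f$. Han and Schlag \cite[Section 1]{HS} ask if an explicit condition on the phase can guarantee localization in the absence of symmetry. Ge, You and Zhao \cite[Section 1.1]{GYZ} suggest that evenness is necessary, both for a simple arithmetic description of the good phases and for the stability of these phases under changes of the potential. Theorem~\ref{main} proves this necessity for analytic potentials of cosine type.

\begin{corollary}\label{cor}
Let $\omega$ be Diophantine and let $f$ be real-analytic and of cosine type. There is $\lambda_0$ such that the following alternative holds.

{\rm (a)} If $f$ is symmetric, then for almost every $\theta$ the operator $H_{\lambda,\theta}$ has Anderson localization for all $\lambda>\lambda_0$.

{\rm (b)} If $f$ is not symmetric, then for almost every $\theta$ the operator $H_{\lambda,\theta}$ has purely singular continuous spectrum for a dense $G_\delta$ set of $\lambda>\lambda_0$.
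\end{corollary}

Part (a) is the theorem of \cite{GYZ}; part (b) is new. It shows that a condition on $\theta$ which guarantees localization for all $\lambda$ in some subinterval of $(\lambda_0,\infty)$, however short, can hold only on a null set of phases. This is so even if the condition is allowed to depend on $f$ and $\omega$. We make no claim about moderate couplings, or about energies at which $f$ takes its value more than twice.

An arbitrarily small asymmetry is enough. For example, the function
$$
f(\theta)=\cos2\pi\theta+s\sin4\pi\theta
$$
is of cosine type for $|s|<1/2$. It falls under (a) if $s=0$ and under (b) otherwise.

\section{Auxiliary material}

{\it Notations.} We put $\e=1/\lambda$ and work with $h_{\e,\theta}=\e H_{1/\e,\theta}$, whose spectral parameter is denoted by $t$. The integrated density of states of this family is $N_\e(t)$. We write $\Gamma=\Z+\omega\Z$. A null set is a set of Lebesgue measure zero.

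For $t$ in the interior of $I$, the solutions of $f(\theta)=t$ are simple. We denote them by $\theta_\pm(t)$, where $\pm f'(\theta_\pm)>0$. By Rouch\'e's theorem and compactness, we can fix $r>0$ and a compact interval $I'$, containing $I$ in its interior, so that $f$ is holomorphic near the strip $|\im\theta|\leq2r$ and the following holds. For every $t$ in a complex neighborhood of $I'$, the function $f-t$ has exactly two zeros modulo $1$ in this strip, and both satisfy $|\im\theta|<r$.

Let $U=e^{2\pi i\theta}$, and let ${\mathcal W}$ be the Banach algebra of functions $\sum a_kU^k$ with the norm $\sum|a_k|e^{2\pi r|k|}$. For $s>0$, let ${\mathcal A}_s$ consist of the series
$$
X=\sum_{n\in\Z}X_n(\theta)S^n,\qquad \|X\|_s=\sum_n\|X_n\|_{\mathcal W}\,e^{2\pi s|n|}<\infty .
$$
With the rules $S\varphi(\theta)=\varphi(\theta+\omega)S$, $S^*=S^{-1}$ and $U^*=U^{-1}$, it is a Banach $*$-algebra. For real $\theta$, it acts on $\ell^2(\Z)$ by
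$$
(\pi_\theta(X)u)_m=\sum_nX_n(\theta+m\omega)u_{m+n}.
$$
In particular, $h_{\e,\theta}=\pi_\theta(h_\e)$, where $h_\e=f+\e\Delta$ and $\Delta=S+S^{-1}$. The elements $b(S)=\sum b_nS^n$ with constant coefficients form a commutative subalgebra ${\mathcal B}_s$. We identify them with the functions $b(x)=\sum b_ne^{2\pi inx}$, holomorphic for $|\im x|<s$. Self-adjoint elements correspond to functions that are real on $\R$.

The direct integrals $\int^\oplus\pi_\theta(X)\,d\theta$ generate a finite factor with the trace $\tau(X)=\int_\T X_0(\theta)\,d\theta$. The spectral distribution of $h_\e$ with respect to $\tau$ is $dN_\e$. The Fuglede--Kadison determinant is defined by $\log\det X=\tau(\log|X|)$. It is multiplicative, and $\log\det e^X={\rm Re}\,\tau(X)$; see \cite{FK}.

\begin{lemma}\label{inertia}
Let $P=P^*$ and an invertible $M$ belong to a finite factor. Then the negative spectral projections of $P$ and $M^*PM$ have equal traces, and
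$$
\log\det(M^*PM)=2\log\det M+\log\det P.
$$
\end{lemma}

The second assertion is multiplicativity. For the first, let $p$ and $q$ be the two projections, in this order. The form of $M^*PM$ is strictly negative on the closed subspace $M^{-1}{\rm Ran}\,p$, whose dimension is $\tau(p)$. This subspace meets ${\rm Ran}(1-q)$ trivially, so $\tau(p)\leq\tau(q)$. The opposite inequality follows in the same way.

\bigskip

We shall use Eliasson's reducibility theorem \cite{E92} in its discrete form \cite{HA}. Let ${\mathcal N}\subset[0,1]$ be the null set of numbers that are not Diophantine with respect to $\omega$.

\begin{lemma}\label{eliasson}
There is $\eta>0$, depending on $\omega$, with the following property. Let $q$ be $1$-periodic, real on $\R$, holomorphic and bounded by $\eta$ for $|\im x|<1$. Let $N$ be the integrated density of states for the potential $q(x+n\omega)$ at a real energy $E$. If $N\notin{\mathcal N}$, then there are an analytic map $B:\R/2\Z\to SL(2,\R)$ and a number $\rho$ such that $2\rho\in\pm N+\Gamma$ and
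$$
B(x+\omega)^{-1}\begin{pmatrix}E-q(x)&-1\\1&0\end{pmatrix}B(x)
$$
is the constant rotation through the angle $2\pi\rho$.
\end{lemma}

The next statement says that $h_\e-t$ is congruent to an operator with a pure cosine potential. The center $c/2$ of this cosine depends on both $t$ and $\e$.

\begin{proposition}\label{congr}
There are $\e_0>0$ and real-analytic maps
$$
(t,\e)\mapsto c\in\R,\qquad (t,\e)\mapsto M\in{\mathcal A}_1,\qquad (t,\e)\mapsto b=b^*\in{\mathcal B}_1,
$$
defined near $I'\times[-\e_0,\e_0]$, such that $M$ is invertible and
\begin{equation}\label{MPM}
h_\e-t=M^*PM,\qquad P=2\cos(2\pi\theta-\pi c)+b(S).
\end{equation}
The function $\gamma=2\log\det M$ is real-analytic. There is a real function $b_0(t)$ such that $\|b-b_0(t)\|_1\leq C|\e|$. For $t$ in the interior of $I$,
\begin{equation}\label{c0}
c(t,0)=\theta_+(t)+\theta_-(t)\mod 1.
\end{equation}
\end{proposition}

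The proof is given in the Appendix. The proposition is a perturbative operator version of a structure found by Ge and Jitomirskaya \cite{GJ}: at acceleration one, the center of the dual dynamics is a scalar phase times an $SL(2,\R)$ cocycle. We prove it directly because we need joint analyticity in $t$ and $\e$, up to $\e=0$.

If $c(\cdot,0)$ were a constant $a$, then \eqref{c0} would give $f(a-\theta)=f(\theta)$ on an arc, and hence on $\T$. This is the only place where we use that $f$ is not symmetric. After decreasing $\e_0$, we may therefore assume the following:
\begin{itemize}
\item $c$ and $\gamma$ are holomorphic in $D\times\{|\e|<\e_0\}$, where $D=\{t\in\C:{\rm dist}(t,I')<d\}$ for some $d>0$;
\item $c(\cdot,\e)$ is not constant for any $|\e|<\e_0$;
\item Lemma~\ref{eliasson} applies to $q=b-b_0(t)$.
\end{itemize}

\section{Proof of Theorem~\ref{main}}

The proof follows a single eigenvalue as the coupling changes. If eigenvalues are not absent for a generic $\e$, then one of them survives on a whole interval of couplings. We show in this section that such an eigenvalue must move along a common level curve of $c(t,\e)$ and $N_\e(t)$. In the next section we show that this can happen only for a null set of phases.

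The last sentence of the theorem is standard. For large $\lambda$ the Lyapunov exponent is positive at all energies \cite{SS}. Hence there is no absolutely continuous spectrum for almost every phase \cite[Chapter 9]{CFKS}, and therefore for every phase \cite{LS}. If $f(\theta+n\omega)\in I$, then testing $H_{\lambda,\theta}$ on $\delta_n$ gives a point of the spectrum within distance $\sqrt2$ of $\lambda I$. This point lies in the interior of $\lambda I'$ when $\lambda$ is large. So it suffices to study
$$
{\mathcal P}_\theta=\{\e\in(0,\e_0):\ h_{\e,\theta}\ \text{has an eigenvalue in}\ I'\}.
$$
We must show that it is an $F_\sigma$ set, and that it has empty interior for almost every $\theta$.

\bigskip

Fix $t\in I'$ and $0<\e<\e_0$. Together with $P$, consider its Aubry dual
$$
(\widehat H_xy)_n=y_{n+1}+y_{n-1}+b(x+n\omega)y_n .
$$
It is the image of $P$ under the representation that sends $e^{-i\pi c}U$ to the shift $y_n\mapsto y_{n-1}$ and $S$ to multiplication by $e^{2\pi i(x+n\omega)}$. On each monomial $U^kS^n$, the $x$-average of the $(0,0)$ matrix element in this representation equals $\tau$. Thus the density of states measure of $\widehat H_x$ is the spectral distribution of $P$. Let $\widehat N(t,\e)$ and $\widehat L(t,\e)$ be the integrated density of states and the Lyapunov exponent of $\widehat H_x$ at energy $0$. The Thouless formula \cite[Chapter 9]{CFKS} gives $\widehat L=\log\det P$. By Lemma~\ref{inertia},
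\begin{equation}\label{NL}
N_\e(t)=\widehat N(t,\e),\qquad \int\log|s-t|\,dN_\e(s)=\gamma(t,\e)+\widehat L(t,\e).
\end{equation}

Suppose now that $t$ is an eigenvalue of $h_{\e,\theta}$, with a real eigenfunction $u$. Put
$$
\phi=\theta-\frac{c(t,\e)}2,\qquad v(u)=\sum_nf'(\theta+n\omega)u_n^2 .
$$

\begin{lemma}\label{eig}
In this situation:

{\rm (a)} $v(u)=0$ if and only if $2\phi\in\Gamma$;

{\rm (b)} $\widehat L(t,\e)=0$;

{\rm (c)} either $N_\e(t)\in{\mathcal N}$, or $N_\e(t)\in\pm2\phi+\Gamma$.
\end{lemma}

{\it Proof.} Eigenvalues of $h_{\e,\theta}$ are simple. So, by \eqref{MPM}, the vector $w=\pi_\theta(M)u$ spans the kernel of $\pi_\theta(P)$. It satisfies
\begin{equation}\label{w}
2\cos2\pi(\phi+m\omega)\,w_m+\sum_nb_nw_{m+n}=0 .
\end{equation}
Apply $\pi_\theta$ to \eqref{MPM}, differentiate in $\theta$, and evaluate the quadratic form on $u$. The terms containing the derivative of $\pi_\theta(M)$ vanish, and we get
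\begin{equation}\label{j}
v(u)=-4\pi j(w),\qquad j(w)=\sum_m\sin2\pi(\phi+m\omega)\,|w_m|^2 .
\end{equation}
Define
$$
\psi(x)=\sum_mw_me^{-2\pi imx},\qquad
\Psi(x)=\begin{pmatrix}\psi(x)\\ e^{2\pi i\phi}\psi(x-\omega)\end{pmatrix},\qquad
A(x)=\begin{pmatrix}-b(x)&-1\\1&0\end{pmatrix}.
$$
Here $\Psi\in L^2(\T;\C^2)$, and $A$ is the transfer matrix of $\widehat H_x$ at energy $0$. Equation \eqref{w} becomes
\begin{equation}\label{bloch}
A(x)\Psi(x)=e^{-2\pi i\phi}\Psi(x+\omega)\qquad\text{for a.e. }x .
\end{equation}
By ergodicity, $\Psi\neq0$ almost everywhere. Since $A\in SL(2,\R)$, the function $\im(\Psi_2\overline{\Psi_1})$ is invariant under $x\mapsto x+\omega$. Hence it is equal almost everywhere to its integral, which is $j(w)$.

(a) If $j(w)=0$, then $\overline\Psi=\mu\Psi$ with a measurable unimodular function $\mu$. By \eqref{bloch} and its complex conjugate, $\mu(x+\omega)=e^{-4\pi i\phi}\mu(x)$. This forces $2\phi\in\Gamma$.

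Conversely, let $2\phi+k\omega\in\Z$. Since $\overline{b_n}=b_{-n}$, the sequence $\widetilde w_m=\overline{w_{k-m}}$ also solves \eqref{w}, and $j(\widetilde w)=-j(w)$. The kernel is one-dimensional and $\|\widetilde w\|=\|w\|$, so $\widetilde w$ is a unimodular multiple of $w$. Therefore $j(w)=0$. This use of simplicity goes back to Puig \cite{P}.

(b) By \eqref{bloch}, the $n$-step transfer matrix maps $\Psi(x)$ to a vector of norm $\|\Psi(x+n\omega)\|$. For almost every $x$, these norms return infinitely often to a compact subset of $(0,\infty)$. If $\widehat L$ were positive, Oseledets' theorem would make them tend to $0$ or to $\infty$.

(c) Let $N_\e(t)\notin{\mathcal N}$. By \eqref{NL}, we can apply Lemma~\ref{eliasson} with $q=b-b_0(t)$ and $E=-b_0(t)$. Write $B^{-1}\Psi$ in a basis that diagonalizes the rotation. By \eqref{bloch}, one of its components is a non-zero function $\Phi\in L^2(\R/2\Z)$ satisfying $\Phi(x+\omega)=e^{2\pi i(\phi\pm\rho)}\Phi(x)$. Comparing Fourier coefficients, we find that $2\phi\pm2\rho\in\Gamma$. $\Box$

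\bigskip

The first consequence is that a non-null set of phases produces a non-null set of eigenvalues.

\begin{lemma}\label{null}
Fix $\e\in(0,\e_0)$ and a null set $Z\subset I'$. Then the set of $\theta$ for which $h_{\e,\theta}$ has an eigenvalue in $Z$ is null.
\end{lemma}

{\it Proof.} Consider all triples $(\theta,t,u)$, where $t\in Z$ and $u$ is a real unit vector with $h_{\e,\theta}u=tu$. If $v(u)=0$, then $2\theta\in c(Z,\e)+\Gamma$ by Lemma~\ref{eig}(a). This set is null, because $c$ is Lipschitz.

For two triples $(\theta,t,u)$ and $(\theta',t',u')$, we have
\begin{align*}
(t-t')\langle u,u'\rangle&=\sum_n\bigl(f(\theta+n\omega)-f(\theta'+n\omega)\bigr)u_nu_n'\\
&=(\theta-\theta')\Bigl(v(u)+O\bigl(|\theta-\theta'|+\|u-u'\|\bigr)\Bigr).
\end{align*}
Since $\ell^2(\Z)$ is separable, the triples with $|v(u)|\geq1/m$ can be divided into countably many classes, within each of which the error term is at most $1/(2m)$. In each class, $|\theta-\theta'|\leq2m|t-t'|$. So the phases of one class form a Lipschitz image of a subset of $Z$, which is null. $\Box$

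\bigskip

We now come to the surviving eigenvalues.

\begin{lemma}\label{branch}
For every $\theta$, the set ${\mathcal P}_\theta$ is an $F_\sigma$. If it has an interior point, then there are an interval $J\subset(0,\e_0)$ and a function $t_\theta:J\to I'$, with Lipschitz constant at most $4$, such that $t_\theta(\e)$ is an eigenvalue of $h_{\e,\theta}$ and
\begin{equation}\label{level}
c(t_\theta(\e),\e)={\rm const},\qquad N_\e(t_\theta(\e))={\rm const},\qquad \e\in J.
\end{equation}
\end{lemma}

{\it Proof.} Let $\xi$ run through a countable dense subset of $\ell^2(\Z;\R)$. Let $K_\xi$ be the set of pairs $(t,\e)\in I'\times(0,\e_0)$ for which there is a real vector $u$ with
\begin{equation}\label{K}
h_{\e,\theta}u=tu,\qquad u_0^2+u_1^2=1,\qquad \|u-\xi\|\leq1/10 .
\end{equation}
Balls are weakly compact, so $K_\xi$ is relatively closed. Since $I'$ is compact, the projection of $K_\xi$ to $(0,\e_0)$ is relatively closed as well. The union of these projections is ${\mathcal P}_\theta$, which proves the first assertion.

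Suppose that ${\mathcal P}_\theta$ contains an interval. By Baire's theorem, the projection of some $K_\xi$ contains an interval $J$. If $(t,\e,u)$ and $(t',\e',u')$ both satisfy \eqref{K}, then
$$
\langle u,u'\rangle\geq\tfrac12\|u\|\|u'\|,\qquad (t-t')\langle u,u'\rangle=(\e-\e')\langle\Delta u,u'\rangle .
$$
Hence $|t-t'|\leq4|\e-\e'|$, and over $J$ the set $K_\xi$ is the graph of a Lipschitz function $t_\theta$. The vector $u=u(\e)$ is determined uniquely by \eqref{K}, so it depends weakly continuously on $\e$. Its norm is lower semi-continuous, and is therefore continuous at every point of a residual subset $J_c\subset J$. At these points, $u(\e)$ is continuous in norm and $v(u(\e))$ is continuous.

The function $\phi(\e)=\theta-c(t_\theta(\e),\e)/2$ is continuous. Assume that it is not constant on any subinterval of $J$, and put
$$
J_{\rm res}=\{\e\in J:\ 2\phi(\e)\in\Gamma\}.
$$
This set is dense, by the intermediate value theorem. It is also meager, being a countable union of level sets of $\phi$. Choose $\e\in J_c\setminus J_{\rm res}$. By Lemma~\ref{eig}(a), $v$ does not vanish at this point but vanishes on $J_{\rm res}$. This contradicts the continuity of $v$ at $\e$. So, after shrinking $J$, the function $\phi$ is constant. This is the first relation in \eqref{level}.

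The function $N_\e(t)$ is continuous in $t$ and satisfies $N_{\e'}(t)\leq N_\e(t+2|\e-\e'|)$. Hence $N_\e(t_\theta(\e))$ is continuous on $J$. By Lemma~\ref{eig}(c), its values lie in the fixed null set ${\mathcal N}\cup(\pm2\phi+\Gamma)$. Therefore it is constant. $\Box$

\section{Continuation of the logarithmic potential}

It remains to prove that the set $\Xi$ of phases for which ${\mathcal P}_\theta$ has an interior point is null. We assume the contrary. The relations \eqref{level} then hold on many curves, and we shall convert them into an identity between holomorphic functions.

For $\im t>0$ and real $\e$, put
$$
\Lambda(t,\e)=\int\log(s-t)\,dN_\e(s)=\tau\bigl(\log(h_\e-t)\bigr),
$$
with the principal branch of the logarithm. The last expression is holomorphic in both variables for $\im t>2|\im\e|$, since the spectrum of $h_\e-t$ then lies in the open lower half-plane. Let $D^+=D\cap\{\im t>0\}$ and
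$$
F(t,\e)=\Lambda(t,\e)-\gamma(t,\e),\qquad t\in D^+,\quad -\e_0<\e<\e_0 .
$$
Let $0<\e<\e_0$ and $t\in I'$. By \eqref{NL}, the function $\log|s-t|$ is integrable with respect to $dN_\e(s)$. If $z\to t$ non-tangentially, then $|s-z|\geq{\rm const}\,|s-t|$ for all real $s$. So dominated convergence gives
\begin{equation}\label{bv}
\lim_{z\to t}F(z,\e)=\widehat L(t,\e)-i\pi N_\e(t).
\end{equation}
By Lemma~\ref{eig}(b) and \eqref{level}, {\it these boundary values are constant along each curve $t_\theta$}.

There are only countably many intervals with rational endpoints. Hence there are $\e_1<\e_2$ and a non-null set $\Xi'\subset\Xi$ such that $t_\theta$ is defined on $[\e_1,\e_2]$ for all $\theta\in\Xi'$. By Lemma~\ref{null}, the set
$$
{\mathcal E}=\{t_\theta(\e_1):\ \theta\in\Xi'\}
$$
is not null. The derivative $c_t(\cdot,\e_1)$ has finitely many zeros in $I'$. So we can find $t_*\in I'$ such that $c_t(t_*,\e_1)\neq0$ and every neighborhood of $t_*$ meets ${\mathcal E}$ in a non-null set.

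Near $(t_*,\e_1)$, the implicit function theorem gives a unique holomorphic function $T$ with
$$
c\bigl(T(t,\e),\e\bigr)=c(t,\e_1),\qquad T(t,\e_1)=t .
$$
It is real for real arguments. Take a small disc $O$ centered at $t_*$ and a small $\beta>0$. For $\e\in[\e_1,\e_1+\beta]$, the map $T(\cdot,\e)$ is conformal on $O$ and increasing on its real diameter. Thus it sends the upper half $O^+$ of the disc into $D^+$ and preserves non-tangential approach to the real axis.

If $t=t_\theta(\e_1)\in O$ with $\theta\in\Xi'$, then $t_\theta(\e)=T(t,\e)$ for these $\e$. This follows from \eqref{level}, the uniform Lipschitz bound, and the uniqueness of $T$. Consequently, for each such $\e$, the holomorphic function
$$
O^+\ni t\mapsto F\bigl(T(t,\e),\e\bigr)-F(t,\e_1)
$$
has non-tangential limit $0$ at every point of ${\mathcal E}\cap O$. The set of all points with this limit is Borel, so it has positive measure. By Privalov's theorem \cite[Chapter III]{K}, a holomorphic function with this property vanishes identically.

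Differentiating the resulting identity in $\e$, and using $T_\e=-c_\e/c_t$, we obtain
\begin{equation}\label{pde}
c_t\,F_\e=c_\e\,F_t
\end{equation}
on an open subset of $D^+\times(-\e_0,\e_0)$. This product is connected, and both sides of \eqref{pde} are real-analytic on it. Therefore \eqref{pde} holds on all of it. In particular, it holds near $\e=0$, where perturbation theory applies.

Write the Taylor expansions at $\e=0$ as
$$
F=\sum_nF_n(t)\e^n,\qquad \Lambda=\sum_n\Lambda_n(t)\e^n,\qquad t\in D^+ .
$$
The function $\theta_+(t)-\theta_-(t)$ is strictly increasing in the interior of $I$, and the points $k\omega$, $k\geq1$, are dense in $\T$. So there are an interior point $t_1$ of $I$ and an integer $k\geq1$ such that
\begin{equation}\label{res}
\theta_+(t_1)-\theta_-(t_1)=k\omega\mod1
\end{equation}
and $c_t(t_1,0)\neq0$. In a bidisc centered at $(t_1,0)$ we have $c_\e/c_t=\sum q_n(t)\e^n$ with holomorphic coefficients. Equation \eqref{pde} now reads
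\begin{equation}\label{rec}
(n+1)F_{n+1}=\sum_{m=0}^nq_m\,F_{n-m}',\qquad n\geq0 .
\end{equation}

By Proposition~\ref{pole} in the Appendix, $\Lambda_0'$ extends holomorphically to a neighborhood of $t_1$. The same is true of $F_0'$, since $\gamma$ is holomorphic. By \eqref{rec} and induction, every $F_n$ with $n\geq1$ extends to a neighborhood of $t_1$, and hence so does every $\Lambda_n$ with $n\geq1$. But Proposition~\ref{pole} also shows that $\Lambda_{2k}$ is unbounded near $t_1$. This contradiction proves that $\Xi$ is null, and Theorem~\ref{main} follows.

\bigskip

Baire category arguments for the absence of eigenvalues were used by Gordon \cite{G} and by del Rio, Makarov and Simon \cite{DMS} for rank one perturbations. Jitomirskaya and Simon \cite{JS} treated generic phases of even potentials by means of reflections. For an even potential the center of reflection does not move with $\lambda$, and \eqref{pde} is an empty statement. This is why one arithmetic condition can serve for all couplings in that case.

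\section{Appendix}

We first establish the congruence \eqref{MPM}. The argument is a symmetric form of the Weierstrass preparation theorem in the algebra ${\mathcal A}_2$.

\bigskip

{\it Proof of Proposition~\ref{congr}.} {\it Step 1: the case $\e=0$.} Let $t$ be real and close to $I'$. Let $z_1,z_2$ be the values of $U$ at the two zeros of $f-t$ in the strip. Their sum and product are analytic in $t$. The pair $\{z_1,z_2\}$ is invariant under $z\mapsto1/\bar z$. Therefore $z_1z_2=e^{2\pi ic_0(t)}$ with a real-analytic real function $c_0$, and
$$
p=e^{-i\pi c_0}U^{-1}(U-z_1)(U-z_2)=2\cos(2\pi\theta-\pi c_0)+b_0(t)
$$
with real $b_0$. The quotient $(f-t)/p$ is holomorphic and has no zeros for $|\im\theta|\leq2r$, and it is real on $\T$. Replacing $c_0$ by $c_0+1$ if necessary, we make it positive on $\T$. Thus
$$
f-t=g^2p ,
$$
where $\log g\in{\mathcal W}$ is real on $\T$ and analytic in $t$. For $t$ in the interior of $I$, we have $c_0=\theta_++\theta_-$ modulo $1$.

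{\it Step 2: division by $p$.} If $e^{-2\pi r}<|z|<e^{2\pi r}$, then the map $\varphi\mapsto(\varphi-\varphi|_{U=z})/(U-z)$ is bounded on ${\mathcal W}$. Indeed, on each $U^k$ it gives a geometric sum of norm at most $Ce^{2\pi r|k|}$. Applying this with $z=z_1$ and $z=z_2$, we see that
$$
{\mathcal W}\oplus\C^2\ni(q,\alpha,\beta)\mapsto pq+\alpha+U\beta\in{\mathcal W}
$$
is onto. It is clearly one-to-one. Its inverse is therefore bounded and analytic in $t$.

Dividing each coefficient of $X\in{\mathcal A}_2$ in this way, we get $X=pQ+\alpha(S)+U\beta(S)$ with $Q\in{\mathcal A}_2$ and $\alpha,\beta\in{\mathcal B}_2$. If $X=X^*$, we average this identity with its adjoint and obtain
\begin{equation}\label{div}
X=pY+Y^*p+Z .
\end{equation}
Here $Y=Q/2$, and $Z$ is the self-adjoint part of $\alpha(S)+U\beta(S)$. The maps $X\mapsto Y$ and $X\mapsto Z$ are bounded, real-linear and analytic in $t$.

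{\it Step 3: the nonlinear equation.} We look for a self-adjoint $X\in{\mathcal A}_2$ such that the corresponding $Y$ and $Z$ satisfy
\begin{equation}\label{nl}
(1+Y)^*(p+Z)(1+Y)=p+\e\,g^{-1}\Delta g^{-1}.
\end{equation}
By \eqref{div}, the left side equals $p+X$ plus quadratic and cubic terms in $X$. The analytic implicit function theorem gives a solution $X(t,\e)=O(\e)$, real-analytic near $I'\times[-\e_0,\e_0]$, if $\e_0$ is small. Multiplying \eqref{nl} by $g$ on both sides, we find that
$$
h_\e-t=g(1+Y)^*(p+Z)(1+Y)g .
$$
Moreover,
$$
p+Z=Ua(S)+a(S)^*U^{-1}+\widetilde b(S),
$$
where $a=e^{-i\pi c_0}+O(\e)$ and $\widetilde b=\widetilde b^{\,*}=b_0+O(\e)$ in ${\mathcal B}_2$.

{\it Step 4: making $a$ constant.} Write $\log a=\ell_1+i\ell_2$, where $\ell_1,\ell_2\in{\mathcal B}_2$ are real on $\R$, and $\ell_2=-\pi c_0$ at $\e=0$. Define $c$ by $\int_\T\ell_2\,dx=-\pi c$, and solve
$$
\chi_1(x+\omega)+\chi_1(x)=-\ell_1(x),\qquad \chi_2(x+\omega)-\chi_2(x)=\ell_2(x)+\pi c,
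$$
with $\int_\T\chi_2\,dx=0$. The divisors satisfy
$$
|e^{2\pi in\omega}\pm1|\geq\tfrac12|e^{4\pi in\omega}-1|\geq{\rm const}\,|n|^{-\sigma},\qquad n\neq0 .
$$
So the solution operators are bounded from ${\mathcal B}_2$ to ${\mathcal B}_1$. The functions $\chi_1,\chi_2$ are real on $\R$, analytic in $(t,\e)$, and $O(\e)$.

Put $K=e^{\chi_1+i\chi_2}$. Since $SU=e^{2\pi i\omega}US$, we have
$$
K^*UaK=U\,\overline{K(x+\omega)}\,a(x)K(x)=e^{-i\pi c}U .
$$
Hence $P=K^*(p+Z)K$ has the form \eqref{MPM} with $b=e^{2\chi_1}\widetilde b$, and we can take
$$
M=K^{-1}(1+Y)g .
$$
This element is invertible for small $\e_0$. Finally,
$$
\log\det M=-\int_\T\chi_1\,dx+{\rm Re}\,\tau\bigl(\log(1+Y)\bigr)+\int_\T\log g\,d\theta
$$
is real-analytic in $(t,\e)$. $\Box$

\bigskip

The second statement locates the first singularity that the resonance \eqref{res} produces in the perturbation series for $\Lambda$.

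\begin{proposition}\label{pole}
Let $t_1$ be an interior point of $I$ satisfying \eqref{res} with some $k\geq1$. Then $\Lambda_0'$ extends holomorphically from the upper half-plane to a neighborhood of $t_1$, while $|\Lambda_{2k}(t)|\to\infty$ as $t\to t_1$, $\im t>0$.
\end{proposition}

{\it Proof.} Put $R=(f-t)^{-1}$. Then $\Lambda_0'=-\int_\T R\,d\theta$. Expanding $\Lambda_\e=\tau\bigl((h_\e-t)^{-1}\Delta\bigr)$, the derivative of $\Lambda$ with respect to $\e$, in a Neumann series, we get
\begin{equation}\label{walks}
\Lambda_{2k}(t)=-\frac1{2k}\,\tau\bigl((R\Delta)^{2k}\bigr)
=-\frac1{2k}\sum\int_\T\prod_{i=1}^{2k}\frac{1}{f(\theta+m_i\omega)-t}\,d\theta .
\end{equation}
The sum is over the nearest neighbor walks $0=m_0,m_1,\dots,m_{2k}=0$ on $\Z$.

The functions $\theta_\pm(t)$ are holomorphic near $t_1$. If $t$ is close to $t_1$ and $\im t>0$, then $\im\theta_+(t)>0>\im\theta_-(t)$. Move the contour of integration to $\im\theta=r$. The integral over the new contour is holomorphic near $t_1$. For $\Lambda_0'$, the only other term is $-2\pi i/f'(\theta_+(t))$, and the first assertion follows.

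In \eqref{walks}, we pick up the residues at the points $\theta_+(t)-m\omega$, where $m$ is a site of the walk. Such a residue is holomorphic near $t_1$ unless, at $t=t_1$, the pole coincides with a pole $\theta_-(t)-m'\omega$, where $m'$ is another site of the walk. By \eqref{res} and the irrationality of $\omega$, this means that $m-m'=k$.

A closed walk of length $2k$ that visits two sites at distance $k$ goes straight from one to the other and back. There are exactly $2k$ such walks. By translation invariance, each of them gives the integral
$$
\int_\T\frac{\Pi(\theta,t)\,d\theta}{(f(\theta)-t)(f(\theta+k\omega)-t)},\qquad
\Pi(\theta,t)=\prod_{j=1}^{k-1}\frac1{(f(\theta+j\omega)-t)^2}.
$$
Its only exceptional pole is $\theta_+(t)-k\omega$. Therefore, up to a function holomorphic near $t_1$,
$$
\Lambda_{2k}(t)=-\frac{2\pi i\,\Pi(\theta_+(t)-k\omega,t)}{f'(\theta_+(t))\,\bigl(f(\theta_+(t)-k\omega)-t\bigr)} .
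$$
As $t\to t_1$, the point $\theta_+(t)-k\omega$ tends to $\theta_-(t_1)$, so the denominator tends to zero. The numerator has a finite non-zero limit, because for $0<j<k$ the point $\theta_-(t_1)+j\omega$ differs from both $\theta_-(t_1)$ and $\theta_+(t_1)$. $\Box$

\end{document}
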